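\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathring{R}}
\newcommand{\eps}{\varepsilon}
\def\qed{\quad \vrule height7.5pt width4.17pt depth0pt}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\begin{document}

\begin{center}
\textbf{Open Sets of Conformal Infinities with Infinitely Many Einstein Fillings}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\medskip

\begin{abstract}
We show that every sphere of dimension at least three, and every closed three-manifold, carries an open set of conformal classes, each of which is the conformal infinity of infinitely many topologically distinct asymptotically hyperbolic Einstein manifolds. The same holds for every connected oriented boundary of dimension at least three. The number of fillings grows superexponentially with their size. We first build an Einstein cobordism from the given boundary to a hyperbolic manifold, and then close off its hyperbolic ends in many ways, with estimates that do not depend on the choice.
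\end{abstract}

\section{Introduction}

This article is about how badly uniqueness can fail in the Dirichlet problem for asymptotically hyperbolic Einstein metrics. We will show that one conformal class can have fillings of unbounded topological complexity, that this persists when the class is perturbed, and that it happens on every oriented boundary. We first recall the setting and the earlier examples, and then state the results and outline the proof.

\begin{definition}
Let $X$ be the interior of a compact $(n+1)$-manifold $\bar X$ with boundary defining function $x$. A metric $g$ on $X$ is asymptotically hyperbolic (AH) if $x^2g$ extends to a $C^2$ metric on $\bar X$ for which $|dx|=1$ on $\partial X$. The class $[\gamma]$ of the induced metric on $\partial X$, always assumed smooth, is the conformal infinity. If also $\Ric_g=-ng$, we call $(X,g)$ an AHE manifold.
\end{definition}

\begin{definition}
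A filling of $(M,[\gamma])$ is a connected AHE manifold with that conformal infinity. Two fillings are equivalent if some isometry between them extends to a $C^1$ diffeomorphism equal to the identity on $M$. An AHE manifold is nondegenerate if the operator $L=\nabla^*\nabla-2\Rm$ on symmetric $2$-tensors has no $L^2$ kernel.
\end{definition}

Graham and Lee \cite{GL} filled all classes close to the round one on $S^n$. Biquard \cite{Bi} and Lee \cite{Le} did the same near any nondegenerate AHE manifold. These fillings are locally unique. The AdS/CFT correspondence, however, calls for a sum over all fillings of a given class, so one would like to know how many there are.

Hawking and Page \cite{HP} found classes on $S^1\times S^2$ with more than one filling. Anderson \cite{A2} found infinitely many fillings of a flat torus. Craig \cite{Cr} obtained infinitely many homotopy types by applying higher-dimensional Dehn filling \cite{A3,Ba} to geometrically finite hyperbolic manifolds; see also \cite{ACRST}. He pointed out that his fillings of a given class share one Euler characteristic, and that every class he knew to have infinitely many fillings was conformally flat. Aharony, Urbach and Weiss \cite{AUW} describe infinitely many solutions for certain products of two spheres, at one critical ratio of the radii and with at most two topologies. G.~Li \cite{Li} has constructed AHE four-manifolds with unbounded second Betti number, whose conformal infinities are allowed to vary but have uniformly positive Yamabe constant.

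These examples leave room for the hope that a generic class has finitely many fillings, or at least finitely many topological types of them when the boundary is as simple as a sphere. Our main result shows that this is false.

\begin{theorem}\label{main}
Let $M^n$, $n\ge 3$, be a closed connected manifold which bounds a compact manifold, orientable if $M$ is orientable. Then there are a nonempty $C^3$-open set $\mathcal U$ of conformal classes on $M$ and a constant $c>0$ such that every $[\gamma]\in\mathcal U$ has the following properties.
\begin{enumerate}
\item[(a)] It has nondegenerate fillings with arbitrarily large first Betti number. In particular it has fillings of infinitely many homotopy types.
\item[(b)] For all large $m$, it has at least $m^{cm}$ inequivalent fillings whose compactifications can be triangulated with at most $m$ simplices.
\end{enumerate}
\end{theorem}

The hypothesis holds for all spheres and all closed connected three-manifolds. Since $\mathcal U$ is open, its generic element is not conformally flat. When $n$ is odd, the Euler characteristics of our fillings are unbounded. The phenomenon can also be produced locally.

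\begin{theorem}\label{local}
Let $M^n$, $n\geq3$, be connected, and suppose that $(M,[\gamma_0])$ has a nondegenerate filling. For every open ball $\Omega\subset M$, the set $\mathcal U$ of Theorem \ref{main} can be taken to contain a class equal to $[\gamma_0]$ outside $\Omega$. No orientability assumption is needed here.
\end{theorem}

These results fall short of solving the Dirichlet problem. They do not decide whether a prescribed class has a filling. Theorem \ref{main} also leaves out orientable manifolds that bound only non-orientably.

The proof has two steps. Let $N$ consist of two copies of a suitable closed hyperbolic $n$-manifold, and give $N\times\R$ its Fuchsian hyperbolic metric. In the first step we attach handles at one end, keeping the metric Einstein, until the boundary at that end becomes $M$. For $1$-handles this is the construction of Mazzeo and Pacard \cite{MP}, who raised the question of other surgeries. For handles of higher index hyperbolic space alone is not an adequate model. We use a one-parameter family of Einstein metrics and let the parameter vary slowly along the core of the handle, in the spirit of Gromov--Lawson surgery \cite{GrL}.

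In the second step we replace the two untouched ends by a compact hyperbolic manifold whose boundary $N$ has a wide collar. Wide collars were used for Einstein gluing by Fine and Premoselli \cite{FP}. The use of subgroup separability to keep the submanifold fixed, and of norms mixing H\"older and $L^2$ terms, follows Hamenst\"adt and J\"ackel \cite{HJ}. Covering spaces give many choices for the compact piece, as in \cite{Lu,BGLM}. The essential point is that the linearized equation can be inverted with one bound for all of them, so that a single open set of boundary data serves for all.

Throughout, $n\ge3$ and $\Delta=\mathrm{div}\,\mathrm{grad}$. The curvature action is normalized by $\Rm g=\Ric$, and $\lambda$ denotes the largest eigenvalue of $\Rm$ at a point. Thus $\lambda=1$ on hyperbolic space. We write $E=\Ric+ng$.

Section 2 constructs the approximate solutions for both steps. Section 3 sets up the function spaces and the perturbation argument. Section 4 contains the uniform estimates for $L$, and Section 5 proves Theorems \ref{main} and \ref{local}.

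\section{Construction of Approximate Solutions}

We start with the models for a handle of index $k$, where $1\le k\le n-1$. Put $q=n-k\geq1$. For $\kappa\in[-1,0]$ let $(\Hy^k_\kappa,\sigma_\kappa)$ be the simply connected space form of curvature $\kappa$. On $\R^{q+1}\times\Hy^k_\kappa$ consider
\begin{equation}\label{model}
g_\kappa=dt^2+a(t)^2g_{S^q}+b(t)^2\sigma_\kappa,\qquad a(0)=b'(0)=0,\quad a'(0)=b(0)=1 .
\end{equation}
With $A=a'/a$, $B=b'/b$ and $H=qA+kB$, the Einstein equations are $qa''/a+kb''/b=n$ and
\begin{equation}\label{ode}
A'+HA=n+\frac{q-1}{a^2},\qquad B'+HB=n+\frac{(k-1)\kappa}{b^2}.
\end{equation}
This is the standard singular initial value problem for a doubly warped product. For small $t$ it has a unique solution, which defines a smooth metric depending smoothly on $\kappa$ (see \cite{Bo,EW}; the sign of $\kappa$ plays no role). If $\kappa=-1$ or $k=1$, then $a=\sinh t$, $b=\cosh t$, and $g_\kappa$ is hyperbolic. For $q=1$ these are the AdS black holes with hyperbolic or flat horizon.

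The curvature operator of (\ref{model}) is diagonal. Labelling directions by $t$, $a$ and $b$, we write the sectional curvatures as
\[
K_{tb}=-1-u,\quad K_{ab}=-1-v,\quad K_{bb}=-1+w,\quad K_{ta}=-1+w_1,\quad K_{aa}=-1+w_2 .
\]

\begin{proposition}\label{models}
Let $k\ge2$. The solution exists for all $t$, and $b\ge\cosh t$. Moreover:
\begin{enumerate}
\item[(i)] $0\le u\le v$, $0\le w\le1$ and $u+qv=(k-1)w$. If $q=1$, then $u=v$.
\item[(ii)] Each of $A$, $B$ has the form $1+c(\kappa)e^{-2t}+O(e^{-5t/2})$, and this expansion can be differentiated in $t$ and $\kappa$.
\item[(iii)] $\lambda\le1+(n+1)v$.
\item[(iv)] For $s\ge k-1$ we have $-\Delta b^{-s}\ge\big(s(n-s)+s^2w\big)b^{-s}$.
\end{enumerate}
\end{proposition}
\textbf{Proof:} By definition $b''/b=1+u$, $AB=1+v$ and $B^2=1-w+\kappa/b^2$. The Einstein equations say
\begin{equation}\label{trace}
qw_1=ku,\qquad w_1+(q-1)w_2=kv,\qquad u+qv=(k-1)w .
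\end{equation}
Differentiation gives $w'=-2B(w+u)$ and $v'=A(u-v)-B(w_1+v)$. With $z=v-u$ and (\ref{trace}), these become
\begin{equation}\label{uz}
u'=q(A-B)z-nBu,\qquad z'=-(q+1)Az+(1-1/q)B(nu+qz).
\end{equation}
At $t=0$ we have $w=1+\kappa$ and $u=v=(k-1)(1+\kappa)/(q+1)$. We may assume $\kappa>-1$, so that $u(0)>0$.

By (\ref{ode}), $a^qb^k(A-B)$ is nondecreasing, so $A\ge B$. As long as $u>0$ we have $B>0$. The second equation in (\ref{uz}), multiplied by $a^{q+1}$, then gives $z\ge0$, with $z=0$ if $q=1$. The first gives $u'\ge-nBu$, so $u$ never vanishes. Hence $b\ge\cosh t$ and $0\le w\le(1+\kappa)b^{-2}$. This proves (i).

It follows that $0<B\le1$ and that $A=(1+v)/B$ stays positive and finite, so the solution is global. It also follows that $A-1$ and $B-1$ are $O(e^{-2t})$. By (\ref{ode}), the pair $(A-1,B-1)$ solves a constant coefficient linear system with eigenvalues $-n$ and $-2n$, whose forcing term has the form $ce^{-2t}+O(e^{-4t})$. Since $n\geq 3$, this gives the expansion in (ii). The $\kappa$-derivatives of $A$, $B$, $\log a$ and $\log b$ satisfy the differentiated equations, whose coefficients converge at the rate $e^{-2t}$. They are therefore bounded, and the same argument applies to them.

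On off-diagonal tensors the eigenvalues of $\Rm$ are the numbers $-K_{ij}\le1+v$. On diagonal tensors, $\Rm h=h-(\mathrm{tr}\,h)g+Wh$, where the matrix $W$ has zero diagonal and $W_{ij}=K_{ij}+1$. By (i) and (\ref{trace}), $w_1\ge0$, and $w_2\geq0$ when it is defined. So $W$ becomes a nonnegative matrix when we change the signs of the $k$ coordinates of type $b$. Apply that matrix to the positive vector with entries $k$ in the directions $t,a$ and $q+1$ in the directions $b$. The entries get multiplied by
\[
(n+1)u,\qquad (n+1)v,\qquad (n+1)\frac{u+qv}{q+1}
\]
respectively. The largest of these bounds the spectral radius, which proves (iii).

Finally,
\begin{equation}\label{lap}
-\Delta b^{-s}=s\big[q+1+u+qv-(s-k+1)B^2\big]b^{-s}.
\end{equation}
Substituting $B^2\le1-w$ and $u+qv=(k-1)w$ gives (iv). \qed

\medskip
Now let $(X,g)$ be an AHE manifold, possibly disconnected. By \cite[Theorem A]{CDLS} and \cite{FG}, any representative $\gamma$ of the conformal infinity determines a collar in which
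\begin{equation}\label{collar}
g=x^{-2}(dx^2+\gamma_x),\qquad \gamma_x=\gamma+x^2\gamma_{(2)}+O(x^{5/2}),
\end{equation}
with $\gamma_x$ smooth in $x$ and $x^n\log x$. We use the smooth structure on $\bar X$ given by this collar.

Let $S\subset\partial X$ be a framed embedded $(k-1)$-sphere, with induced metric $g_S$. Normal coordinates identify a neighborhood of $S$ in $\partial X$ with a neighborhood of the zero section in $S\times\R^{q+1}$. Let $\zeta\in\R^{q+1}$ be the normal variable, and put
\[
R=(x^2+|\zeta|^2)^{1/2},\qquad \bar g_0=dx^2+|d\zeta|^2+g_S .
\]
Then $x^2g=\bar g_0+e$, where $e$ has no $dx$ components, $e=O(R)$ and $\partial_xe=O(x)$. The substitution $x=R/\cosh t$, $|\zeta|=R\tanh t$ gives
\begin{equation}\label{neck}
x^{-2}\bar g_0=dt^2+\sinh^2t\;g_{S^q}+\cosh^2t\;\frac{dR^2+g_S}{R^2}.
\end{equation}
The last factor is an almost hyperbolic cylinder which widens as $R\to0$. We will flatten it gradually and close it with a very large disk.

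Fix a metric $\sigma^0$ on the $k$-disk which is a product near the boundary $(S,g_S)$. Fix a smooth nondecreasing function $P$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For small $\eps>0$ set
\[
p(y)=\int_0^yP(\eps y')\,dy',\qquad \ell=\eps^{-2}e^{p(1/\eps)},\qquad R(y)=e^{p(y)}/\ell .
\]
To the disk with metric $\ell^2\sigma^0$ attach the cylinder $\{y\ge0,\ R(y)\le\eps\}\times S$ with metric $dy^2+R(y)^{-2}g_S$. Call the result $(D,\sigma^\eps)$. Put $\kappa=-P(\eps y)^2$ on the cylinder. On the original disk put $\kappa=0$ and $R=1/\ell$. The curvature of $\sigma^\eps$ is $\kappa+O(\eps)$, and all derivatives of $\kappa$ are $O(\eps)$. On the handle $\mathcal H=\R^{q+1}\times D$ define
\begin{equation}\label{handle}
g^\eps=dt^2+a(t,\kappa)^2g_{S^q}+b(t,\kappa)^2\sigma^\eps .
\end{equation}
Where $\eps^2\le R\le\eps$ we have $\kappa=-1$ and $dy=dR/R$, so (\ref{handle}) coincides with (\ref{neck}).

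Let $X_\eps$ be the union of $\mathcal H$ and $X\setminus\{R<\eps^2\}$ along this region. It is the interior of $\bar X$ with a $k$-handle attached along $S$. We extend $g^\eps$ by $x^{-2}(\bar g_0+P(R/\eps-1)e)$ on $\{\eps\le R\le2\eps\}$, and by $g$ beyond. The conformal infinity is unchanged outside $\{|\zeta|\le2\eps\}$. Extend $x$ to a smooth positive function on $X$, and $R$ to one on $\bar X\setminus S$. Then $b=R/x$ extends the function $b$ from $\mathcal H$ to all of $X_\eps$.

Call a metric \emph{admissible} if $|E|=O(x^2)$ and it is the sum of an AH metric with smooth compactification and a tensor all of whose covariant derivatives are $O(x^{5/2})$.

\begin{proposition}\label{approx1}
The metrics $g^\eps$ are admissible. They have bounded geometry, and $\log b$ has bounded derivatives, uniformly in $\eps$. Moreover:
\begin{enumerate}
\item[(i)] $|\nabla^jE|\le C_j\,\eps\, b^{-2}$.
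\item[(ii)] As $b\to\infty$ we have $\lambda\to1$, $|\nabla\log b|\to1$ and $\Delta\log b\to n$, uniformly in $\eps$.
\item[(iii)] Suppose $\eps_i\to0$ and that $b(p_i)$ is bounded. Along a subsequence, either the $p_i$ stay in a compact subset of $X$, or $(X_{\eps_i},g^{\eps_i},b,p_i)$ converges smoothly to a model $(g_\kappa,b)$.
\end{enumerate}
\end{proposition}
\textbf{Proof:} On $\mathcal H$ we compare $g^\eps$ near each point with the Einstein metric $g_\kappa$ obtained by freezing $\kappa$. For $t\le1$ the two are $O(\eps)$-close, with derivatives. For $t\ge1$ use the Gauss and Codazzi equations of the level sets of $t$. The component $E(\partial_t,\partial_t)$ vanishes. The tangential part of $E$ is the difference between the Ricci tensors of the actual and frozen level sets, so it is $O(\eps e^{-2t})$. For a unit vector $Y$ tangent to $D$,
\[
E(\partial_t,Y)=-qY(A)-(k-1)Y(B)-q(A-B)Y(\log a)=O(\eps e^{-3t})
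\]
by Proposition \ref{models}(ii).

For a metric $x^{-2}\bar g$ with $\bar g=dx^2+\gamma_x$, the conformal change formula gives
\begin{equation}\label{conf}
|E|\le C\big(x^2|\Ric_{\bar g}|_{\bar g}+x|\partial_x\gamma_x|_{\bar g}\big).
\end{equation}
On $\{\eps\le R\le2\eps\}$ both terms are $O(x^2/\eps)=O(\eps b^{-2})$. Elsewhere $E=0$. Derivatives are estimated in the same way, and (i) follows.

Admissibility, the uniform bounds and (ii) follow from Proposition \ref{models}(ii) on $\mathcal H$. Off $\mathcal H$ they follow from (\ref{collar}) and $|\nabla^j\log R|=O(x/R)$ for $j\geq1$. In (iii), if $R(p_i)$ is bounded below, then so is $x(p_i)$. If $R(p_i)\to0$, then the base metric in (\ref{handle}) or (\ref{neck}) converges to some $\Hy^k_\kappa$, since its injectivity radius tends to infinity, and $e$ tends to zero. \qed

\medskip
Handles of these indices are enough for our purposes.

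\begin{lemma}\label{cob}
Let $M$ be as in Theorem \ref{main}, and let $\Sigma^n$ be closed, connected and orientable. Then $\Sigma\sqcup\Sigma$ can be changed into $M$ by attaching finitely many handles of indices between $1$ and $n-1$.
\end{lemma}
\textbf{Proof:} Take the interior connected sum of $\Sigma\times[0,1]$ with a connected manifold bounded by $M$, orientable if $M$ is. This cobordism can be built on $M$ from handles of indices $1,\dots,n$, in increasing order. After the $1$-handles the boundary is a connected sum of $M$ with copies of $S^1\times S^{n-1}$. Indeed, no twisted summand occurs if $M$ is orientable, and twisting makes no difference if it is not. The same manifold is obtained by attaching trivial $(n-1)$-handles instead. So we pass from $M$ to $\Sigma\sqcup\Sigma$ using indices between $2$ and $n$. The dual handles have the stated indices. \qed

\medskip
We turn to the compact hyperbolic pieces. The free quotient in the next lemma comes from Lubotzky's argument \cite{Lu}.

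\begin{lemma}\label{cores}
There are a closed connected orientable hyperbolic manifold $\Sigma^n$ and a number $\iota>0$ with the following property. For every $T>0$ there is a closed hyperbolic manifold $Y_T^{n+1}$, of injectivity radius at least $\iota$, in which $\Sigma$ is totally geodesic with embedded normal neighborhood $\Sigma\times[-T-2,T+2]$. Furthermore, $\pi_1(Y_T)$ maps onto a nonabelian free group $F$ by a homomorphism which is trivial on $\pi_1(\Sigma)$.
\end{lemma}
\textbf{Proof:} By \cite{Mi}, some closed orientable hyperbolic $(n+1)$-manifold contains a closed embedded orientable totally geodesic hypersurface. The fundamental group of such a hypersurface is separable, that is, an intersection of finite index subgroups \cite{Be}. It has infinite index in the fundamental group of each complementary component. So we can choose a finite quotient in which these indices are at least $3$.

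In the corresponding regular cover $Y$, the graph dual to the preimage of the hypersurface has all valences at least $3$. Its fundamental group is therefore nonabelian and free. Let $\Sigma$ be a component of the preimage. The map to the graph is surjective on $\pi_1(Y)$ and trivial on $\pi_1(\Sigma)$.

Only finitely many nontrivial double cosets of $\pi_1(\Sigma)$ correspond to geodesic arcs of length at most $2T+5$ meeting $\Sigma$ orthogonally at both ends. By separability, some finite index subgroup contains $\pi_1(\Sigma)$ and avoids them. It defines the cover $Y_T$, and its image in the free group has finite index. \qed

\medskip
Put $N=\Sigma\sqcup\Sigma$, with its hyperbolic metric $\gamma_N$. Suppose that $(Z,g)$ is a connected nondegenerate AHE manifold with conformal infinity
\begin{equation}\label{Z}
(M,[\gamma])\sqcup(N,[\gamma_N]),\qquad M\ \mbox{connected}.
\end{equation}
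We will produce $Z$ in Section 5. The expansion (\ref{collar}) is determined by the boundary metric below order $n$ \cite{FG}. So at the ends corresponding to $N$, with $\tau=\log(2/x)$,
\begin{equation}\label{fuchs}
g=d\tau^2+\cosh^2\tau\;\gamma_N+O(e^{-(n-1/2)\tau}),
\end{equation}
where the error and its derivatives are measured with respect to $g$.

A subgroup $\Gamma\subset F$ of finite index $d$ defines a $d$-fold cover $Y_\Gamma$ of $Y_T$, to which $\Sigma$ lifts together with its neighborhood. Cut $Y_\Gamma$ along one lift. The result $Y'_\Gamma$ has boundary $N$ and a collar on which the metric is $d\tau^2+\cosh^2\tau\,\gamma_N$, $0\le\tau\le T+2$. Define
\[
X_\Gamma=\big(Z\setminus\{\tau>T+1\}\big)\cup\big(Y'_\Gamma\setminus\{\tau<T\}\big),
\]
and interpolate between the two metrics on $\{T\le\tau\le T+1\}$. The manifold $X_\Gamma$ is connected, and its only boundary is $M$. Finally, let $\gamma'$ be a smooth metric on $M$ with $\|\gamma'-\gamma\|_{C^3}\le\eta$. In the collar of $M$ add $x^{-2}(\gamma'-\gamma)$, multiplied by a fixed cutoff function of $x$ equal to $1$ near $M$. We obtain an admissible metric $g_{\Gamma,\gamma'}$ with conformal infinity $[\gamma']$.

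\section{Analytic Preliminaries}

Fix $\alpha=1/4$ and $\delta=7/4$. Then
\begin{equation}\label{delta}
\delta(n-\delta)\ge 35/16>2 .
\end{equation}
Let $C^{j,\alpha}$ be the intrinsic H\"older spaces of symmetric $2$-tensors, and let $C^{j,\alpha}_\mu=x^\mu C^{j,\alpha}$. We will use Lee's Fredholm theorem.

\begin{theorem}\label{lee} (\cite[Theorem C and Proposition D]{Le})
For an AH metric with $C^{2,\alpha}$ compactification and $0<\mu<n$, the operator $L:C^{2,\alpha}_\mu\to C^{0,\alpha}_\mu$ is Fredholm of index zero, and its kernel is the $L^2$ kernel.
\end{theorem}

The choice of norm on $C^{j,\alpha}_\delta$, $j=0,2$, matters because we need uniform estimates. On $X_\eps$ we set
\[
\|h\|_j=\|b^\delta h\|_{C^{j,\alpha}}.
\]
On $X_\Gamma$ fix a thin collar $\{x<x_1\}$ of $M$ with complement $X_\Gamma^-$. Fix a smooth positive function $\omega$, equal to $x^\delta$ on this collar and to $1$ outside a slightly larger one. We set
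\[
\|h\|_j=\|h/\omega\|_{C^{j,\alpha}}+\|h\|_{H^j(X_\Gamma^-)} .
\]
Both norms dominate the unweighted H\"older norm uniformly. Since $\delta<2$, Proposition \ref{approx1} gives
\begin{equation}\label{err1}
\|E(g^\eps)\|_0\le C\eps .
\end{equation}
On $X_\Gamma$ the interpolation region has volume $O(e^{nT})$. The change of boundary metric produces an error $O(\eta x^2)$, by the formula behind (\ref{conf}). With (\ref{fuchs}), this gives
\begin{equation}\label{err2}
\|E(g_{\Gamma,\gamma'})\|_0\le C\big(\eta+e^{-(n-1)T/2}\big),
\end{equation}
with $C$ independent of $T$ and $\Gamma$.

We have two tools for estimating $L$. The first is Koiso's Weitzenb\"ock formula \cite{Ko}. For compactly supported $h$, the integral of $|\nabla h|^2+\langle\Ric\circ h-\Rm h,h\rangle$ is a sum of squares, so
\begin{equation}\label{koiso}
\int\langle Lh,h\rangle\ge\int(n-\lambda-|E|)\,|h|^2 .
\end{equation}
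In particular, hyperbolic AHE manifolds are nondegenerate.

The second is a maximum principle. Call a positive function $\psi$ a \emph{barrier} on an open set $U$ if, on $U$, $|\nabla\log\psi|$ is bounded and $\Delta\psi+2\lambda\psi\le-c\psi$ for some $c>0$.

\begin{lemma}\label{max}
Let $\psi$ be a barrier on an open subset $U$ of a complete manifold of bounded curvature. If $|h|/\psi$ is bounded on $U$, then
\[
\sup_U\frac{|h|}\psi\le\max\Big\{\sup_{\partial U}\frac{|h|}\psi,\ \frac2c\sup_U\frac{|Lh|}\psi\Big\}.
\]
\end{lemma}
\textbf{Proof:} Take a proper function $\varrho\ge0$ with bounded gradient and Hessian. For small $\theta>0$, $\psi_\theta=\psi e^{\theta\varrho}$ is a barrier with constant $c/2$, and $|h|/\psi_\theta$ attains its maximum on $\bar U$. At a positive interior maximum, $\Delta|h|\le-(2\lambda+c/2)|h|$. Kato's inequality gives $\Delta|h|\ge-2\lambda|h|-|Lh|$. So $c|h|\le2|Lh|$ at that point. Now let $\theta\to0$. \qed

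\medskip
The next proposition reduces everything to a linear estimate.

\begin{proposition}\label{perturb}
For each $\Lambda$ there is $\eps_0>0$ with the following property. Let $g_0$ be one of the metrics $g^\eps$ or $g_{\Gamma,\gamma'}$. Suppose that $\|E\|_0\le\eps_0$ and
\begin{equation}\label{est}
\|h\|_2\le\Lambda\|Lh\|_0\qquad\mbox{for all }h\in C^{2,\alpha}_\delta .
\end{equation}
Then there is $h$, with $\|h\|_2\le4\Lambda\|E\|_0$, such that $g_0+h$ is a nondegenerate AHE metric with the same conformal infinity as $g_0$.
\end{proposition}
\textbf{Proof:} By (\ref{est}) and Theorem \ref{lee}, $L$ is invertible for every weight $\mu\in(0,n)$. We use the Einstein operator in Bianchi gauge,
\[
\Phi(g)=\Ric_g+ng+\mathrm{div}_g^*\,\beta(g),\qquad \beta(g)=-\mathrm{div}_{g_0}g+\tfrac12d\,\mathrm{tr}_{g_0}g ,
\]
where $\mathrm{div}^*_g$ is the symmetrized covariant derivative. We have $2\Phi(g_0+h)=2E+Lh+Q(h)$. Here $Q(h)$ is the sum of $E\circ h+h\circ E$ and terms at least quadratic in $(h,\nabla h,\nabla^2h)$. For small $h,h'$, pointwise estimates give
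\[
\|Q(h)-Q(h')\|_0\le C\big(\|E\|_0+\|h\|_2+\|h'\|_2\big)\|h-h'\|_2
\]
with uniform $C$. So $h\mapsto-L^{-1}(2E+Q(h))$ is a contraction of the ball of radius $4\Lambda\|E\|_0$. Its fixed point is smooth by elliptic regularity. The metric $g=g_0+h$ satisfies $\Phi(g)=0$ and $\Ric_g<0$, and $\beta(g)\to0$ at infinity. These three conditions imply $\Ric_g=-ng$ \cite{Bi}.

It remains to check boundary regularity and nondegeneracy. Use components in a frame that is smooth up to the boundary and orthonormal to leading order. By admissibility, those of $E$ are $x^2$ times smooth functions, up to $O(x^{5/2})$. The operator $L$ has no indicial root in $(0,n)$ \cite{GL,Le}. Hence there is $h_2$, whose components are $x^2$ times smooth functions, with $Lh_2+2E\in C^{0,\alpha}_{5/2}$. Since $2\delta>5/2$, we get $L(h-h_2)\in C^{0,\alpha}_{5/2}$, and so $h-h_2\in C^{2,\alpha}_{5/2}$. Thus $x^2g$ is $C^{2,\alpha}$ up to the boundary. Finally, $L_g$ is a small perturbation of $L_{g_0}$, so it is injective on $C^{2,\alpha}_\delta$. By Theorem \ref{lee}, $g$ is nondegenerate. \qed

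\section{Control of the Inverse}

We now prove (\ref{est}) for both families. In each case we argue by contradiction and pass to a limit, so we need to know that the limits have no kernel. We begin with the models.

If $g_\kappa$ is hyperbolic, then (\ref{lap}) holds with $u=v=0$ and $0\le B<1$. It gives
\begin{equation}\label{hyp}
-\Delta b^{-\delta}\ge\delta\min\{q+1,n-\delta\}\,b^{-\delta}\ge\tfrac{35}{16}\,b^{-\delta}.
\end{equation}
So in this case $b^{-\delta}$ is a barrier on the whole space.

\begin{proposition}\label{liouville}
On any of the models $g_\kappa$, a solution of $Lh=0$ with $|h|\le Cb^{-\delta}$ vanishes.
\end{proposition}
\textbf{Proof:} If $k=1$, apply Lemma \ref{max} and (\ref{hyp}). From now on $k\geq2$.

Suppose first that $n\ge4$, and put $s=n-3/4$. We claim that $b^{-s}$ is a barrier everywhere. By Proposition \ref{models}(iii) and (iv), it is enough to find a positive lower bound for
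\[
\Theta=s(n-s)-2+s^2w-2(n+1)v .
\]
Note that $s(n-s)-2\ge7/16$. If $q\ge2$, then $2v\le(n-3)w$ and $(n+1)(n-3)\le s^2$, so $\Theta\ge7/16$. If $q=1$, then $2v=(n-2)w$, and $\Theta$ is an affine function of $w\in[0,1]$. It is at least $7/16$ at $w=0$ and equals $n/4$ at $w=1$. This proves the claim.

By (\ref{delta}), $b^{-\delta}$ is a barrier where $b$ is large. Hence $b^{-\delta}+C'b^{-s}$ is a barrier everywhere when $C'$ is large, and Lemma \ref{max} gives $h=0$.

Now let $n=3$, so that $k=2$ and $q=1$. Here we use integral estimates. We have $v=w/2$, so $\lambda\le1+2w$. Proposition \ref{models}(iv) with $s=3$ gives $-\Delta b^{-3}\ge9wb^{-3}$. Therefore $\int|\nabla f|^2\ge\int9w|f|^2$ for compactly supported functions $f$, and by Kato's inequality also for tensors. This and (\ref{koiso}) give the two bounds
\[
\int\langle Lf,f\rangle\ge\int(5w-2)|f|^2,\qquad \int\langle Lf,f\rangle\ge\int(2-2w)|f|^2 .
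\]
Adding them with weights $2/7$ and $5/7$ eliminates $w$:
\begin{equation}\label{gap}
\int\langle Lf,f\rangle\ge\frac67\int|f|^2 .
\end{equation}
Let $\varrho$ be the distance from a point in the factor $\Hy^2_\kappa$, and put $\phi=e^{-3\varrho/4}$. Since $b\ge1$, we have $|\nabla\phi|\le\frac34\phi$. The volume element grows at most like $e^{3t}e^{\varrho}$, while $\phi^2|h|^2\le Ce^{-7t/2}e^{-3\varrho/2}$. So $\phi h\in L^2$, and we may apply (\ref{gap}) to cutoffs of $\phi h$ and pass to the limit. Since $Lh=0$, integration by parts gives
\[
\frac67\int\phi^2|h|^2\le\int|\nabla\phi|^2|h|^2\le\frac9{16}\int\phi^2|h|^2 .
\]
Hence $h=0$. \qed

\begin{proposition}\label{est1}
If $(X,g)$ is nondegenerate, then (\ref{est}) holds for $g^\eps$, with $\Lambda$ independent of $\eps$, for all small $\eps$.
\end{proposition}
\textbf{Proof:} Otherwise there are $\eps_i\to0$ and $h_i$ with $\|h_i\|_2=1$ and $\|Lh_i\|_0\to0$. By the Schauder estimates, $\sup b^\delta|h_i|$ is bounded below. By Proposition \ref{approx1}(ii) and (\ref{delta}), $b^{-\delta}$ is a barrier on $\{b>b_0\}$, with $b_0$ and $c$ independent of $i$. Lemma \ref{max} then gives points $p_i$ with $b(p_i)\le b_0$ at which $|h_i|$ is bounded below.

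By Proposition \ref{approx1}(iii), a subsequence converges to a nonzero solution of $Lh=0$ with $|h|\le Cb^{-\delta}$, defined either on a model or on $X$. Proposition \ref{liouville} excludes the models.

On $X$ the bound $|h|\le C(x/R)^\delta$ does not yet give decay at $S$, so we improve it. As $R\to0$, the pair $(g,b)$ is locally asymptotic to the hyperbolic model, and $\log R$ has bounded derivatives. By (\ref{hyp}), we can choose $R_*>0$ and $0<\nu<1$ so small that both functions $b^{-\delta}R^{\pm\nu}$ are barriers on $\{R<R_*\}$. Apply Lemma \ref{max} with $\psi=b^{-\delta}(R^\nu+\theta R^{-\nu})$ and let $\theta\to0$. On $\{R<R_*\}$ we obtain
\[
|h|\le Cb^{-\delta}R^\nu\le Cx^\nu .
\]
Thus $h\in C^{2,\alpha}_\nu$ on $X$. By Theorem \ref{lee} it lies in the $L^2$ kernel, which contradicts nondegeneracy. \qed

\begin{proposition}\label{est2}
Let $Z$ be as in (\ref{Z}). There are $\Lambda$, $T_0$ and $\eta_0>0$ such that (\ref{est}) holds for $g_{\Gamma,\gamma'}$ whenever $T\ge T_0$ and $\eta\le\eta_0$, for every finite index subgroup $\Gamma\subset F$.
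\end{proposition}
\textbf{Proof:} We first show that there is a fixed compact set $\mathcal K\subset Z$ such that, for large $T$ and small $\eta$,
\begin{equation}\label{loc}
\|h\|_2\le C\Big(\|Lh\|_0+\sup_{\mathcal K}|h|\Big).
\end{equation}
Having taken $x_1$ small, we know from (\ref{delta}) that $x^\delta$ is a barrier on $\{x<x_1\}$. So Lemma \ref{max} bounds $|h|/\omega$ on this collar by the right side of (\ref{loc}), provided $\mathcal K$ contains $\{x=x_1\}$.

Next choose $\tau_1$ so large that $n-\lambda-|E|\ge1$ on $\{\tau_1\le\tau\le T+1\}$, and on the hyperbolic piece beyond it, whenever $T>\tau_1$. This is possible by (\ref{fuchs}). Let $\chi$ be a cutoff function supported in the union of these regions, with gradient supported in $\{\tau_1\le\tau\le\tau_1+1\}$, and equal to $1$ on the hyperbolic piece. By (\ref{koiso}),
\[
\int|\chi h|^2\le\int\langle L(\chi h),\chi h\rangle=\int\chi^2\langle Lh,h\rangle+\int|\nabla\chi|^2|h|^2 .
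\]
Let $\mathcal K$ be the complement in $Z$ of $\{\tau>\tau_1+1\}$ and of the collar $\{x<x_1\}$ of $M$. Then $\|h\|_{L^2(X_\Gamma^-)}$ is also bounded by the right side of (\ref{loc}). The geometry is uniformly bounded, by Lemma \ref{cores}. So interior elliptic estimates bound the $H^2$ and H\"older norms, and (\ref{loc}) follows.

If the proposition fails, there are $T_i\to\infty$, $\eta_i\to0$, subgroups $\Gamma_i$ and tensors $h_i$ with $\|h_i\|_2=1$ and $\|Lh_i\|_0\to0$. By (\ref{loc}), a subsequence converges to a nonzero solution of $Lh=0$ on $Z$. It is square integrable outside the collar of $M$, and it is $O(x^\delta)$ in that collar.

Put $\mu=n/2+1/4$. Since $\mu(n-\mu)>2$, the functions $x^\mu+\theta x^\delta$ are barriers near $M$, uniformly in $\theta>0$. Letting $\theta\to0$ in Lemma \ref{max} gives $h=O(x^\mu)$. So $h\in L^2(Z)$, which contradicts the nondegeneracy of $Z$. \qed

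\section{Conclusions}

Propositions \ref{perturb} and \ref{est1}, together with (\ref{err1}), complete the first gluing.

\begin{proposition}\label{attach}
Let $(X,g)$ be a nondegenerate AHE manifold. Attach a handle of index $k$, $1\le k\le n-1$, along a framed sphere $S\subset\partial X$. The resulting manifold has a nondegenerate AHE metric whose conformal infinity agrees with that of $g$ outside any prescribed neighborhood of $S$.
\end{proposition}

The second gluing gives the following.

\begin{proposition}\label{close}
Let $Z$ be a connected nondegenerate AHE manifold with conformal infinity (\ref{Z}). Then every class in some $C^3$-neighborhood of $[\gamma]$ has properties (a) and (b) of Theorem \ref{main}.
\end{proposition}
\textbf{Proof:} Take $\Lambda$ from Proposition \ref{est2}. By (\ref{err2}), we can fix $T$ large and $\eta$ small so that Proposition \ref{perturb} applies to every $g_{\Gamma,\gamma'}$. Thus, if $\|\gamma'-\gamma\|_{C^3}<\eta$, each $X_\Gamma$ carries a nondegenerate AHE metric with conformal infinity $[\gamma']$. These metrics are uniformly close to $g_{\Gamma,\gamma'}$. Constants below may depend on $T$ but not on $\Gamma$.

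If $\Gamma$ has index $d$, then it is free of rank at least $d+1$, so $b_1(Y_\Gamma)\ge d+1$. We obtained $X_\Gamma$ from $Y_\Gamma$ by exchanging one fixed piece for another. The Mayer--Vietoris sequence gives $b_1(X_\Gamma)\ge d-C$, which proves (a).

The manifold $\bar X_\Gamma$ has a triangulation with at most $Cd$ simplices. The group $F$ has at least $d!$ subgroups of index $d$: let one generator act on $\{1,\dots,d\}$ as a fixed $d$-cycle and a second as an arbitrary permutation, and take the stabilizer of $1$. So (b) will follow if at most $C^d$ of these subgroups give any one equivalence class of fillings.

The set $X_\Gamma^-$ is quasi-isometric to the Schreier graph $G_\Gamma$ of $\Gamma$, with uniform constants. Consider the function
\[
r(p)=\limsup_{\theta\to0}\big(\mathrm{dist}(p,\{x=\theta\})+\log\theta\big).
\]
An equivalence of fillings preserves $r$, because the ratio of the two defining functions tends to $1$ at $M$. Our perturbations are uniformly $O(x^\delta)$, so $r=\log x+O(1)$ in the collar of $M$, and $r\ge-C$ on $X_\Gamma^-$. An equivalence between $X_{\Gamma'}$ and $X_\Gamma$ therefore induces a quasi-isometry $G_{\Gamma'}\to G_\Gamma$ with uniform constants.

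Fix $\Gamma$. There are at most $4^d$ ways to prescribe how many of the $d$ vertices of $G_{\Gamma'}$ map to each vertex of $G_\Gamma$, and these numbers are uniformly bounded. Each labelled edge of $G_{\Gamma'}$ joins vertices whose images are a bounded distance apart, so it can be chosen in boundedly many ways. There are $d$ choices of base vertex. Altogether there are at most $C^d$ possibilities for $\Gamma'$. \qed

\medskip
\textbf{Proof of Theorem \ref{main}:} The hyperbolic metric $d\tau^2+\cosh^2\tau\,\gamma_N$ on $N\times\R$ is nondegenerate by (\ref{koiso}). Attach the handles of Lemma \ref{cob} to the boundary at $\tau=-\infty$, one after another, using Proposition \ref{attach}. The conformal infinity at $\tau=+\infty$ never changes. Each component keeps a nonempty boundary on the side where we work, and $M$ is connected, so the final manifold $Z$ is connected. Now apply Proposition \ref{close}. \qed

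\medskip
\textbf{Proof of Theorem \ref{local}:} Let $X$ be the given filling, and let $Z_0$ be the manifold just constructed for the boundary $S^n$. Use Proposition \ref{attach} to join $X$ and $Z_0$ by a $1$-handle from a point of $\Omega$ to a point of $S^n$. The new boundary is $(M\#S^n)\sqcup N$. Identify $M\#S^n$ with $M$ by a diffeomorphism which is the identity outside $\Omega$. The conformal infinity then equals $[\gamma_0]$ outside $\Omega$, and Proposition \ref{close} applies. \qed

\medskip
The Euler characteristic of $X_\Gamma$ differs from $d\,\chi(Y_T)$ by a constant. For odd $n$ we have $\chi(Y_T)\ne0$, so it is unbounded, in contrast with Dehn filling.

All the classes in $\mathcal U$ have negative Yamabe constant. Indeed, for a class of nonnegative Yamabe constant, the map $\pi_1(M)\to\pi_1(X)$ is onto for every filling $X$ \cite{WY,CG}, and this bounds $b_1(X)$.

Finally, let $n=3$. The renormalized volume $V$ of a filling satisfies $V\le\frac{4\pi^2}3\chi$ by Anderson's Gauss--Bonnet formula \cite{A1}, so $V(X_\Gamma)\le Cd$. We found at least $d!/C^d$ inequivalent fillings for each $d$. It follows that the sum of $e^{-V/G}$ over all fillings of $[\gamma]$ diverges for every $G>0$ and every $[\gamma]\in\mathcal U$. Divergence caused by a superexponential number of topologies was observed by Carlip \cite{Ca}. Here it occurs with fixed conformal infinity, for an open set of boundary data on every closed connected three-manifold.

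\end{document}
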